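\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Icosahedral representations over totally real fields]
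{The Symmetric Fifth Power of an Icosahedral Representation over a Totally Real Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper has three main results. In all of them $F$ is a totally real number field, with absolute Galois group $\cG_F$ and adele ring $\A_F$. A continuous representation $\rho:\cG_F\to GL_2(\C)$ is \emph{icosahedral} if its projective image is $A_5$. It has a companion $\rho'$, which is a twist of its conjugate under $\sqrt5\mapsto-\sqrt5$ (see Section~\ref{S:1}). One calls $\rho$ \emph{strongly modular} if $\rho$ and $\rho'$ both come from cusp forms on $GL(2)$. Under this hypothesis, S.~Wang (\cite[Theorem A]{W}) proved that $\sym^5(\rho)$ comes from a cusp form on $GL(6)$.

Our first result removes the hypothesis.

\begin{main}\label{TM:A}
Let $F$ be totally real, and let $\rho$ be any icosahedral representation of $\cG_F$, with no condition at the real places. Then there is a cuspidal automorphic representation $\Pi$ of $GL_6(\A_F)$ with
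\[
 L(s,\sym^5(\rho))=L(s,\Pi_f).
\]
Furthermore:
\begin{enumerate}
\item There are cuspidal representations $\pi,\pi'$ of $GL_2(\A_F)$ such that, for almost all $v$, the unordered pair $\{\pi_v,\pi'_v\}$ corresponds to $\{\rho_v,\rho'_v\}$.
\item For every $m\equiv0,3,4\pmod5$, $L(s,\sym^m(\rho))$ is the $L$--function of an isobaric automorphic representation of $GL_{m+1}(\A_F)$.
\item If $\rho$ is modular, then it is strongly modular.
\end{enumerate}
\end{main}

For totally odd $\rho$, strong modularity is known by Khare--Wintenberger over $\Q$ (\cite{KW}) and by Pilloni--Stroh in general (\cite{PS}), so Wang's theorem applies. These methods do not reach a $\rho$ which is even at some real place. Proofs of Artin's holomorphy conjecture have appeared very recently; see Liu (\cite{Liu}) and the work of Alp\"oge, Chen and OpenAI discussed there. Over $\Q$, holomorphy implies modularity (see \cite{Bo}). Over other fields the classical converse theorem also asks for twists by Hecke characters of infinite order, which are not Artin representations. We make no use of Artin holomorphy.

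Theorem~\ref{TM:A} stops short of the modularity of $\rho$ itself. In (1) we do not show that the pairing is the same at all places whose Frobenius has projective order $5$. We also do not treat base fields with a complex place.

\medskip

We deduce Theorem~\ref{TM:A} from automorphic induction in degree five. Here the quintic field may have any signature and any Galois group, and the character may have infinite order.

\begin{main}\label{TM:B}
Let $E$ be any quintic extension of a totally real field $F$. Let $r$ be the representation $\Ind_E^F\chi$ of the Weil group, for a unitary Hecke character $\chi$ of $E$, or else the complement of $1$ in $\Ind_E^F1$. If $r$ is irreducible, then there is a cuspidal automorphic representation $\Pi$ with $L(s,r)=L(s,\Pi_f)$.
\end{main}

Kim (\cite{K2}) obtained the case of one particular cubic character of a quintic field attached to a modular odd icosahedral representation.

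The third result is the converse theorem behind Theorem~\ref{TM:B}. Call a cuspidal representation of $GL_2(\A_F)$ \emph{discrete} if all its real components are twists of discrete series. As usual, a completed $L$--function is \emph{nice} if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation.

\begin{main}\label{TM:C}
Let $F$ be totally real, and let $\Pi=\otimes\Pi_v$ be an irreducible admissible representation of $GL_5(\A_F)$ with automorphic central character. Assume that every $\Pi_v$ is tempered and that some $\Pi_u$ is supercuspidal. If $L(s,\Pi\times\sigma)$ is nice for all Hecke characters $\sigma$ and for all discrete $\sigma$ on $GL(2)$, then $\Pi$ is cuspidal automorphic.
\end{main}

The theorem of Cogdell and Piatetski-Shapiro (\cite{CPS2}) requires all twists on $GL(1)$, $GL(2)$ and $GL(3)$.

\medskip

To apply Theorem~\ref{TM:C} we must lift discrete representations from $F$ to $E$. Section~\ref{S:2} does this when $E$ is totally real. It follows the method of congruences of Hida--Maeda and Dieulefait (\cite{HM}, \cite{D}), which had settled $F=\Q$ and, under some restrictions, five real quadratic fields (\cite{DG}). We connect the forms by an integrality argument, modelled on Mazur's proof that the spectrum of the Hecke algebra is connected (\cite{Ma}). The auxiliary primes play the role of the good dihedral primes of \cite{KW}.

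Section~\ref{S:3} passes to fields with complex places. It uses a Poisson formula which involves all extensions of a given degree at once. The underlying space is the linear model of Jacquet and Rallis, and the induction by partial Fourier transforms is inspired by W.~Zhang (\cite{Z}).

Theorem~\ref{TM:C} is proved in Section~\ref{S:4}, with microlocalized vectors in the style of Nelson--Venkatesh (\cite{NV}). Theorems~\ref{TM:B} and~\ref{TM:A} are proved in Section~\ref{S:5}.

\section{Structure Theory and Standard Tools}\label{S:1}

Let $\rho$ be icosahedral, with determinant $\omega$. Its image lies in $\C^\times\Gamma$, where $\Gamma\cong SL_2(\mathbb F_5)$. Let $\gamma\mapsto\gamma'$ be the other two--dimensional irreducible representation of $\Gamma$. If $\rho(g)=c\gamma$, put $\rho'(g)=c\gamma'$.

\begin{lemma}\label{T:101}
Let $E/F$ be the quintic extension fixed by $A_4\subset A_5$.
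\begin{enumerate}
\item $\det\rho'=\omega$, and $\rho(g)$ is conjugate to $\rho'(g)$ unless it has projective order $5$. In particular $\rho|_E\cong\rho'|_E$, and this representation is tetrahedral.
\item $\Ind_E^F1=1\oplus(\rho^\vee\otimes\rho')$. The second summand is irreducible, orthogonal, and of determinant $1$.
\item $\sym^5\rho\cong\rho\otimes\Ad\rho'\otimes\omega^2\cong\rho'\otimes\Ad\rho\otimes\omega^2$, and it is irreducible.
\item If $m\equiv0,3,4\pmod5$, then $\sym^m\rho\cong\sym^m\rho'$. It is a sum of twists, by powers of $\omega$, of $1$, $\rho\oplus\rho'$, $\Ad\rho\oplus\Ad\rho'$, $\rho\otimes\rho'$, and $\sym^j\rho$ for $j=3,4,5$.
\end{enumerate}
\end{lemma}

\begin{proof}
All of this is read from the character table of $\Gamma$ (see \cite[Section 1]{W}). For (4), note that $(\zeta_5^{m+1}-\zeta_5^{-m-1})/(\zeta_5-\zeta_5^{-1})$ is rational for these $m$.
\end{proof}

Cuspidal representations and Hecke characters are taken unitary. For an irreducible admissible $\Pi=\otimes\Pi_v$ and a finite extension $K/F$, the base change $\Pi_K$ is defined place by place through the local Langlands correspondence. When we say that $\Pi_K$ \emph{is automorphic}, we mean that it equals, at every place, an isobaric sum of cuspidal representations.

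\begin{lemma}[\cite{CPS1}, \cite{CPS2}]\label{T:102}
Let $K$ be a number field, $S$ a finite set of finite places, and $\eta$ a Hecke character. Let $\Pi$ be an irreducible admissible representation of $GL_n(\A_K)$ with automorphic central character, whose $L$--function converges in a half plane. Suppose that $L(s,(\Pi\otimes\eta)\times\sigma)$ is nice for every cuspidal $\sigma$ on $GL(m)$, $m\le\max(1,n-2)$, which is unramified at $S$. Then $\Pi$ agrees outside $S$ with a constituent of the space of automorphic forms.
\end{lemma}

\begin{lemma}[{\cite[Proposition 3.6.1]{Ra}}]\label{T:103}
Let $K_1,K_2,\dots$ be distinct cyclic extensions of $K$ of the same prime degree. Let $\Pi$ be an irreducible admissible representation of $GL_n(\A_K)$, and $S$ a finite set of places. Suppose that each $\Pi_{K_j}$ agrees outside $S$ with a cuspidal representation $\Sigma_j$. Then there is a cuspidal $\Sigma$ with $\Sigma_{K_j}=\Sigma_j$ for almost all $j$. In particular $\Sigma_w=\Pi_w$ if $w\notin S$ splits in infinitely many $K_j$.
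\end{lemma}

We always take $K_j=KF_j$. By the Grunwald--Wang theorem, we may prescribe the completions of the $F_j$ at finitely many places. We may also make the $F_j$ disjoint from a given field, and have every other place split in infinitely many of them. The sequence is always chosen in this way.

\begin{lemma}\label{T:104}
Suppose that an isobaric sum $\Pi$ of cuspidal representations corresponds at almost all places to a unitary representation $r$ of the Weil group. Then $L(s,\Pi_v)=L(s,r_v)$ for every finite $v$. If $r$ is irreducible, then $\Pi$ is cuspidal.
\end{lemma}

\begin{proof}
We recall the argument of \cite{DS}. Twist by a character which is trivial at $v$ and highly ramified at the other bad finite places, and divide the two functional equations. The poles of the factors at $v$ are vertically periodic, while those of the gamma factors lie in a horizontal strip. So $L(s,\Pi_v)/L(1-s,\Pi_v^\vee)$ and its analogue for $r_v$ have the same divisor. Local factors have their poles in $\Re s<1/2$, and the first claim follows. For the second, compare the poles of $L(s,\Pi\times\Pi^\vee)$ and $L(s,r\otimes r^\vee)$ at $s=1$, as in \cite{W}.
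\end{proof}

\section{Base Change for Hilbert Modular Forms}\label{S:2}

In this section $E/F$ is any finite extension of totally real fields.

\begin{proposition}\label{T:201}
If $\pi$ is discrete, then $\pi_E$ is automorphic.
\end{proposition}

A \emph{weight two form} is a cuspidal representation of parallel weight two whose central character has finite order. Its $p$--adic representation is written $r_{\pi,p}$. Call $\pi$ \emph{liftable} if $\pi_E$ is automorphic. By local--global compatibility (\cite[Theorem 2.1.1]{BLGGT}), this means that $r_{\pi,p}|_E$ is modular for one, hence every, $p$. Liftability is preserved by $\mathrm{Aut}(\C)$, and CM forms are liftable.

We use two modularity lifting theorems, applied over $E$. Let $\pi,\pi'$ be weight two forms with the same reduction $\bar r$ modulo $p$. If $\pi$ is liftable, then so is $\pi'$, in each of the following cases.
\begin{itemize}
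\item[(L1)] $p$ is odd, $\bar r|_{E(\zeta_p)}$ is irreducible, and if $p=5$ its projective image is not $PSL_2(\mathbb F_5)$ (\cite[Th\'eor\`eme 3.2.2]{BD}).
\item[(L2)] $p=2$, $\bar r|_E$ has non--solvable image, and $\pi,\pi'$ are unramified above $2$ and ordinary at the same places above $2$ (\cite[Theorem 3.3.5]{Ki}).
\end{itemize}

\begin{lemma}\label{T:202}
If $[F:\Q]$ is even, then every weight two form $\pi$ which is unramified above $2$ is liftable.
\end{lemma}

\begin{proof}
Choose a CM weight two form $\pi^0$ unramified above $2$. Let $R$ be a nonempty finite set of odd places outside which $\pi$ and $\pi^0$ are unramified. Let $2^c$ be the number of characters of $\cG_E$ of order at most $2$ which are unramified outside $2R\infty$.

\emph{Auxiliary primes.} Take $k>c+1$, and distinct primes $q_1,\dots,q_k\ge7$ which are prime to $R$ and split completely in $E$. Choose $q_1$ so that the reductions of $r_{\pi,q_1}$ and $r_{\pi^0,q_1}$ are irreducible over $E(\zeta_{q_1})$. This holds for a set of primes of density one (\cite[Proposition 5.3.2]{BLGGT}). Let $Q$ consist of one place $\mathfrak q_i$ of $F$ above each $q_i$. On the pro--$q_i$ Iwahori subgroup $I_i$ of $GL_2(F_{\mathfrak q_i})=GL_2(\Q_{q_i})$, put
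\[
 \lambda_i(g)=\zeta_{q_i}^{\,g_{12}+a_ig_{21}/q_i},\qquad a_i\in\mathbb F_{q_i}^\times .
\]
An irreducible representation containing $\lambda_i$ is supercuspidal. Its parameter is induced from a character $\xi$ of $L_i=\Q_{q_i}(\sqrt{a_iq_i})$, and $\xi$ differs from its conjugate on wild inertia (\cite[\S\S15, 19, 34]{BH}). So if a weight two form contains $\lambda_i$ and $p\ne q_i$, then inertia at $\mathfrak q_i$ acts irreducibly modulo $p$, with projective image of order divisible by $q_i$. In particular (L1) applies if $p$ is odd.

Now let the form contain all the $\lambda_i$ and be unramified outside $R\cup Q$. If its reduction modulo $2$ has solvable image over $E$, then this reduction is induced from a quadratic extension of $E$. That extension is unramified outside $2RQ\infty$, and has completion $L_i$ at all places above $\mathfrak q_i$. The quotient of two such quadratic characters is unramified above $Q$. So at most $2^c$ of the $2^k$ choices of $(L_i)$ can occur. We fix the $a_i$ so as to avoid these choices. Then the image modulo $2$ is always non--solvable over $E$, and in particular the form is not CM.

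\emph{Raising the level.} Let $B$ be the quaternion algebra over $F$ ramified exactly at the real places. Put $U=U_R\prod I_i\prod_{v\notin R\cup Q}GL_2(\cO_v)$, with $U_R$ so small that every $B^\times\cap xUx^{-1}$ is central. Let $\zeta=\zeta_{q_1\cdots q_k}$. Let $M_j$ be the module of $\Z[\zeta]$--valued functions on $B^\times\backslash B^\times_f$ which transform under $U$ by $\lambda_1\cdots\lambda_j$. It has an orthogonal basis indexed by the double cosets.

The Hecke modules $M_{j-1}$ and $M_j$ have the same reduction modulo a prime above $q_j$. By the Jacquet--Langlands correspondence and the lifting lemma of \cite{DS}, each of $\pi$ and $\pi^0$ is therefore joined to an eigenform in $M_k$ by congruences modulo $q_1,\dots,q_k$. Each of these congruences satisfies (L1). It remains to show that the eigenforms in $M_k$ are all liftable as soon as one is.

\emph{Connectedness.} Let $\mathbb T$ be the $\Z[\zeta]$--algebra generated on $M_k$ by the spherical Hecke operators outside $R\cup Q$. This includes $T_v$ for $v\mid2$. Let $e$ be the projector onto the liftable forms. It lies in $\mathbb T\otimes\Q$, by invariance under $\mathrm{Aut}(\C)$. Two eigenforms belonging to the same maximal ideal $\mathfrak m$ are both liftable or both not. In odd characteristic this is (L1), since $k\ge2$. In characteristic $2$ it is (L2), since a form is ordinary at $v\mid2$ exactly when $T_v\notin\mathfrak m$. Hence $e\in\mathbb T$.

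The diagonal entries of $e$ are thus algebraic integers. Under every complex embedding they lie in $[0,1]$, because $e$ is an orthogonal projector. So they are $0$ or $1$, and $e$ is multiplication by a function $\epsilon$ on $B^\times\backslash B_f^\times$. Shrinking $U_R$ gives the same function. The projector commutes with $B_R^\times$, so $\epsilon$ is right invariant under this group. By strong approximation, $\epsilon$ is a linear combination of characters of the reduced norm. It multiplies an eigenform by a scalar, and our eigenforms have no nontrivial self--twist. So $\epsilon$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{T:201}]
We may assume that $\pi$ is not CM. Its weights need not have the same parity, so we work over a CM quadratic extension $M/F$. A twist of $\pi_M$ is regular algebraic and conjugate self--dual. Let $r_p$ be its $p$--adic representation. It is irreducible on every open subgroup, since $\pi$ is not CM and the Hodge--Tate weights are distinct. Choose a large $p$, split in $M$, such that $r_p$ is Fontaine--Laffaille and $\bar r_p|_{EM(\zeta_p)}$ is irreducible (\cite[Proposition 5.3.2]{BLGGT}). The extensions below are chosen to preserve this irreducibility.

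Over a totally real quadratic extension $F_1$ of $F$, transfer $\pi$ to the definite algebra $B$, and restrict it to the group of elements of norm one. This gives an algebraic modular form of weight $\bigotimes\sym^{k_v-2}$. Shrink the level at $p$ until the coefficients are trivial modulo $p$. Then lift the eigenvalues to a form of trivial weight, and extend that form to $B^\times$. We get a weight two form $\pi'$ over $F_1$ with $\Ad\bar r_{\pi',p}\cong\Ad\bar r_p$ over $MF_1$. So the two reductions are twists of each other over $MF_1$.

Choose a totally real solvable extension $F'/F_1$ over which $\bar r_{\pi',p}$, the central character of $\pi'$, and the reduction of the cyclotomic character $\varepsilon$ are trivial at all places above $2p$. The theorem \cite[Th\'eor\`eme 3.2.2]{BD} also produces modular lifts with the types of given local lifts. Using the lift $1\oplus\varepsilon$ above $2p$, we get a weight two form $\pi''$ over $F'$ which has the same reduction and is unramified above $2p$. By Lemma~\ref{T:202}, it lifts to $EF'$.

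Over $EF'M$, the reduction $\bar r_p$ now has a polarized, potentially diagonalizable, automorphic lift, namely a twist of $r_{\pi'',p}$. The representation $r_p$ is potentially diagonalizable too, so it is automorphic over $EF'M$ by \cite[Theorem 4.2.1]{BLGGT}. By solvable descent and local--global compatibility, $\pi_{EM}$ is cuspidal automorphic.

Finally let $M$ vary and apply Lemma~\ref{T:103}. The resulting representation agrees with $\pi_E$ at every finite place. It also agrees at the real places, since a discrete series representation is determined by its base change to $\C$.
\end{proof}

We note that a discrete $\pi$ is tempered everywhere, because $\pi_M$ is (\cite[Theorem 2.1.1]{BLGGT}).

\section{Base Change to Fields with Complex Places}\label{S:3}

A local representation of $GL(2)$ is \emph{primitive} if it is supercuspidal and not dihedral. This can happen only above $2$.

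\begin{proposition}\label{T:301}
Let $\pi$ be a tempered cuspidal representation of $GL_2(\A_F)$ with no primitive component. If $\pi_K$ is automorphic for every totally real $K/F$, then it is automorphic for every finite extension $K/F$.
\end{proposition}

\subsection*{The local spaces}
Fix a nontrivial character $\psi$ of $\A_F/F$, and let $k=F_v$. If $\pi_v$ is not special, it is induced from a unitary character $\lambda$ of a quadratic \'etale $k$--algebra $L$. We take $L$ split when $\pi_v$ is a principal series. If $\pi_v=\mathrm{St}\otimes\mu$, we take $L$ split and $\lambda=(\mu|\cdot|^{1/2},\mu|\cdot|^{-1/2})$. The pairs $(L,\lambda)$ at different places are unrelated.

Let $V$ run over the classes of nondegenerate Hermitian $L$--modules of rank $d$, each with a fixed basis of $\det V$. Let $X(V)$ be the space of pairs $z=(Z,I)$, where $Z$ is a self--adjoint endomorphism of $V$ and $I\in V$. Let $\cS_d$ be the direct sum of the Schwartz spaces of the $X(V)$. Put
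\[
 \delta(z)=I\wedge ZI\wedge\dots\wedge Z^{d-1}I\in L,\qquad
 D(z)=\det\langle Z^iI,Z^jI\rangle_{0\le i,j<d},
\]
and $e_z(t)=\langle(t-Z)^{-1}I,I\rangle$. Call $z$ \emph{regular} if $D(z)\ne0$. A regular point has trivial stabilizer in $U(V)$. The map $z\mapsto e_z$ identifies the regular orbits, for all $V$ together, with the set $\mathcal E_d(k)$ of reduced fractions $Q/P$, where $P$ is monic of degree $d$ and $\deg Q<d$. For $\Phi\in\cS_d$ and regular $z$, define
\[
 O(e_z,\Phi)=|D(z)|^{1/2}\int_{U(V)}\Phi(gz)\,\lambda(\delta(gz))\,dg .
\]
For $d=0$ we have $\cS_0=\C$ and $O(0,\Phi)=\Phi$.

Let $\cF$ be the Fourier transform in $Z$ for the quadratic form $q(Z)=\frac12\tr Z^2$. Let $\cR$ be the Fourier transform in $I$ for the form $\langle I,I\rangle$. Both use self--dual measures and are multiplied by the Weil index of the form. They commute with each other and with $U(V)$.

Let $P$ be separable, and put $K=k[t]/P=k[\theta]$. The elements of $\mathcal E_d(k)$ with denominator $P$ are the $e_x=\tr_{K/k}(x/(t-\theta))$, for $x\in K^\times$. Put $W_{\Phi,P}(x)=O(e_x,\Phi)$. If $Z_0$ has characteristic polynomial $P$, it makes $V$ a line over $K\otimes L$ with a Hermitian form $h$, and $e_{(Z_0,I)}=e_x$ for $x=h(I,I)$. For a Schwartz function $\phi$ on $V$, put
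\[
 W_\phi(h(I,I))=|N_{K/k}h(I,I)|^{1/2}\int_{U(h)}\phi(gI)\,\lambda(N_{K\otimes L/L}(gI))\,dg,
\]
and extend $W_\phi$ by zero. This is the construction of \cite[\S\S1, 3--6]{JL} through the Weil representation. As $h$ varies, these functions span the Kirillov model of the base change of $\pi_v$ to $K$, and the Weyl element $\bw$ acts by $\cR$. In the special case one gets the Kirillov model of the standard module, which contains the base change.

Up to constants, $W_{\Phi,P}$ is a finite sum of integrals of functions $W_\phi$ over the conjugacy classes of such $Z_0$. Hence it lies in the same model, depends continuously on $\Phi$, and satisfies
\begin{equation}\label{E:weyl}
 W_{\cR\Phi,P}=\bw W_{\Phi,P}.
\end{equation}
Conversely, for $Z$ near $Z_0$ write $Z=g(Z)\vartheta(Z)g(Z)^{-1}$, with $\vartheta(Z)\in K$ and $g(Z)\in U(V)$ analytic, and $\log g(Z)$ orthogonal to the Lie algebra of $U(h)$. Let $b$ be a bump function at $Z_0$, and put
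\begin{equation}\label{E:section}
 \Phi(Z,I)=b(Z)\,\lambda(\det g(Z))^{-1}\phi(g(Z)^{-1}I).
\end{equation}
Then $W_{\Phi,P}=cW_\phi$, with $c\ne0$ independent of $\phi$. For nearby $P$ we also get a multiple of $W_\phi$.

Next we lower the rank. Given $y\in k^\times$ and $V'$ of rank $d-1$, let $V$ be $L\oplus V'$ with its form multiplied by $y$, and let $I=(1,0)$. Then
\[
 Z=\begin{pmatrix}a&I'^*\\ I'&Z'\end{pmatrix},\qquad
 e_z=\frac{y}{t-a-e_{z'}},\qquad q(Z)=\tfrac12a^2+\langle I',I'\rangle+q(Z').
\]
Integrate $\Phi(gZg^{-1},gI)\lambda(\det g)$ over representatives $g$ for $U(V)/U(V')$, chosen of size polynomial in $gI$ and $y^{-1}$. This gives a Schwartz function $r_y\Phi$ of $(a,z')$. We scale it so that
\begin{equation}\label{E:reduce}
 O\Big(\frac{y}{t-a-e'},\Phi\Big)=O(e',r_y\Phi(a)).
\end{equation}
If $\cF_a$ denotes the normalized Fourier transform in $a$, the formula for $q$ gives
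\begin{equation}\label{E:factor}
 r_y\cF=\cF_a\,\cR\,\cF\,r_y .
\end{equation}

Let $\cS_d^0$ be the space of those $\Phi$ for which $W_{\Phi,P}$ lies in the base change of $\pi_v$, for every separable $P$. It is all of $\cS_d$ unless $\pi_v$ is special.

\begin{lemma}\label{T:302}
The spaces $\cS_d^0$ are preserved by $\cR$, by $\Phi\mapsto r_y\Phi(a)$, and by $\cF$.
\end{lemma}

\begin{proof}
Let $\pi_v$ be special. The case of $\cR$ is \eqref{E:weyl}. As $L$ is split, $z$ is a triple $(Z,I,J)$ consisting of a matrix, a vector and a covector over $k$. We have $O(e_z,\Phi)=\mu(D(z))O^+(z,\Phi)$, where
\[
 O^+(z,\Phi)=|I\wedge\dots\wedge Z^{d-1}I|\int_{GL_d(k)}\Phi(gz)|\det g|\,dg .
\]
If $Z$ is separable and $I$ is cyclic, this converges for every $J$ and is continuous in $J$. In the Kirillov model of the standard module, the special subrepresentation consists of the functions which tend to $0$ at $0$. So $\Phi\in\cS^0_d$ if and only if $O^+(z,\Phi)=0$ whenever $Z$ is separable, $I$ is cyclic, and $J$ is not cyclic.

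If $z'$ has these three properties, then so does $z$ for all but finitely many $a$. Moreover $O^+(z',r_y\Phi(a))$ is a multiple of $O^+(z,\Phi)$, and it is locally constant in $a$. This settles $r_y$.

For $\cF$, we first claim that the space $\mathcal N_d$ of functions with all $O(e,\Phi)=0$ is stable under $\cF$. It is stable under $\cR$, by \eqref{E:weyl} and local constancy in $e$. The claim then follows by induction from \eqref{E:reduce} and \eqref{E:factor}.

Now let $z$ have the three properties. Write $k^d=V_1\oplus V_2$ with $Z$--stable summands, where $V_1\ne0$ is the largest stable subspace killed by $J$. The component $z_2$ of $z$ on $V_2$ is regular. Put
\[
 \Phi^\flat(Z_1,z_2)=\int_{GL_d(\cO_k)}\int_{\Hom(V_2,V_1)}\int_{V_1}
 \Phi\big(g(Z_1+Z_2+n,\,I_1+I_2,\,J_2)\big)\,dI_1\,dn\,dg .
\]
By the Iwasawa decomposition, $O^+(z,\Phi)$ is a nonzero multiple of $(\mathrm{Orb}_{Z_1}\otimes O^+(z_2))(\Phi^\flat)$, where $\mathrm{Orb}$ is the usual orbital integral on $\mathfrak{gl}(V_1)$. Indeed, the integral over the centralizer of $Z_1$, with the factor $|\det|$, becomes the integral over $I_1$. By local constancy, $\cS_d^0$ is defined by the vanishing of these expressions for all separable $Z_1$ and all regular $z_2$.

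Up to a constant, $(\cF\Phi)^\flat$ is the Fourier transform of $\Phi^\flat$ in $Z_1$ and $Z_2$. The transform in $Z_1$ preserves the vanishing, by Harish-Chandra's density theorem for regular orbital integrals. The transform in $Z_2$ preserves it by the claim.
\end{proof}

Call $z$ \emph{generic} if $e_z$ has a continued fraction $y_1/(t-a_1-y_2/(t-a_2-\cdots))$ of length $d$, with all $y_i\neq0$, such that the fraction and each of its tails have separable denominator. This is a Zariski open and dense condition. It is stable under scaling $Z$ and under scaling $I$.

Let $k$ be $p$--adic. We define \emph{transverse} functions by induction. Every element of $\cS_0$ is transverse. A function $\Phi\in\cS_d$ is transverse if it is supported on $\langle I,I\rangle\ne0$, and if every $\Psi=r_y\Phi(a)$ is transverse, with $\cF\Psi$ and $\cR\cF\Psi$ supported on generic points.

\begin{lemma}\label{T:303}
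Let $\Phi_0$ be supported on generic points, and put $\Phi=\Phi_0\cdot\psi(c_1\langle I,I\rangle+c_2q(Z))$. If $|c_1|$ is large, and then $|c_2|$ is large, $\Phi$ and $\cR\Phi$ are transverse. Moreover $\Phi$, $\cR\Phi$, $\cF\Phi$ and $\cR\cF\Phi$ are supported on generic points.
\end{lemma}

\begin{proof}
Let $q_0$ be a nondegenerate quadratic form and $\phi$ a Schwartz function. For large $|c|$, the Fourier transform of $\phi\cdot\psi(cq_0)$ is a constant times $\phi(-x/c)\psi(-q_0(x)/c)$. This gives the last assertion. It also shows that $\Phi$ and $\cR\Phi$ both have the form $\Phi_1\cdot\psi(c_2q)$, with $\Phi_1$ supported on generic points and independent of $c_2$.

The reduction of such a function is a constant times
\[
 r_y\Phi_1(a)\cdot\psi(c_2\langle I',I'\rangle+c_2q(Z')).
\]
The functions $r_y\Phi_1(a)$ are uniformly locally constant, and are supported in a fixed compact set of generic points. Multiplication by a function of $\langle I',I'\rangle$ preserves transversality. So we conclude by induction.
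\end{proof}

\subsection*{The Poisson formula}
Let $\Phi=\otimes\Phi_v$, with $\Phi_v\in\cS_d^0$ for all $v$. For almost all $v$ we take $\Phi_v$ to be the characteristic function of the integral points, and give $GL_d(\cO_v)$ volume $1$. The class of such $\Phi$ is preserved by $\cF$ and $\cR$, and by $\Phi\mapsto r_y\Phi(a)$ for $y\in F^\times$ and $a\in F$. Put
\[
 \Theta(\Phi)=\sum_{e\in\mathcal E_d(F)}\ \prod_vO(e,\Phi_v).
\]
This converges absolutely. Indeed, the coefficients of $P$ and $Q$ lie in a lattice. The element $g$ is determined by the images of $I,\dots,Z^{d-1}I$, so the finite factors are bounded by a fixed power of $|D|_v^{-1}$. The real factors obey the same bound, multiplied by a rapidly decreasing function of $(P,Q)$.

For separable $P\in F[t]$ put $K=F[t]/P$. For $W$ in the Kirillov model of $\pi_K$, put
\[
 \Delta_K(W)=\sum_{x\in K^\times}(\bw W)(x)-\sum_{x\in K^\times}W(x).
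\]
Fix a finite place $v_0$. If $\Phi_{v_0}$ and $\cR\Phi_{v_0}$ are supported on generic points, then \eqref{E:weyl} gives
\begin{equation}\label{E:voronoi}
 \Theta(\cR\Phi)-\Theta(\Phi)=\sum_{P\text{ separable}}\Delta_K(W_{\Phi,P}).
\end{equation}
The term of $P$ vanishes if $\pi$ has an automorphic base change to each factor of $K$. For then the two sums in $\Delta_K$ are the Fourier expansions of one automorphic form at $\bw$ and at $1$. The constant terms are zero, because at $v_0$ both Kirillov functions have compact support.

\begin{lemma}\label{T:304}
Assume that $\pi_K$ is automorphic whenever $[K:F]<d$. If $\Phi_{v_0}$ is transverse, then $\Theta(\cF\Phi)=\Theta(\Phi)$.
\end{lemma}

\begin{proof}
On both sides only points with $y=\langle I,I\rangle\ne0$ contribute. Apply \eqref{E:reduce}, \eqref{E:factor} and Poisson summation in $a$. It then suffices to show that $\Theta(\cR\cF\Psi)=\Theta(\Psi)$ for each $\Psi=r_y\Phi(a)$. By \eqref{E:voronoi} in degree $d-1$ we have $\Theta(\cR\cF\Psi)=\Theta(\cF\Psi)$. By induction on $d$, this equals $\Theta(\Psi)$.
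\end{proof}

\begin{proof}[Proof of Proposition~\ref{T:301}]
We use induction on $d=[K:F]$, and then on the number of complex places of $K$. By \cite{La} we may assume $d\ge3$. Let $w$ be a complex place of $K$, lying over $v$, and let $w'$ be another place over $v$. Choose a generator $\theta$ of $K$ whose minimal polynomial $P$ is the denominator of some generic point. This is a nonempty Zariski open condition on $\theta$.

\emph{Step 1: the place $v_0$.} Call a Hecke character $\chi$ of $K$ \emph{exceptional} if $|L(s,(\pi_K\otimes\chi)_f)|\gg(s-1)^{-1}$ as $s\to1^+$. Distinct characters are orthogonal on the primes, and the Hecke eigenvalues of $\pi_K$ are at most $2$ in absolute value. So by Cauchy--Schwarz there are at most four exceptional characters. Choose $v_0$ where they, and $\pi$, are unramified.

Define $\Phi_{v_0}$ by \eqref{E:section} and Lemma~\ref{T:303}. Then $W_0=W_{\Phi_{v_0},P}$ is $\psi(c_1\tr x)$ times a nonzero locally constant function, which we take supported in a single coset of the units. Fix a character $\eta$ of the units against which $W_0$ has nonzero integral. For large $|c_1|$, $\eta$ is ramified at every place above $v_0$.

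Let $\mathcal W$ be the space of smooth archimedean vectors $W_\infty$ such that $\Delta_K(W_\infty\otimes W_0\otimes W')=0$ for all vectors $W'$ at the remaining places. It is closed. The functional $\Delta_K$ is invariant under translation by $K^\times$. So, by weak approximation, $\mathcal W$ is stable under translation by $K_\infty^\times$.

\emph{Step 2: a supply of vectors in $\mathcal W$.} Suppose that $\cF\Phi_\infty$ is supported where $Z$ has fewer non--real eigenvalues than $\theta$, counted over all the real places. We claim that $W_{\Phi_\infty,P}\in\mathcal W$. Realize a given pure tensor $W'$ by \eqref{E:section}. Lemma~\ref{T:304}, applied to $\Phi$ and to $\cR\Phi$, gives
\[
 \Theta(\cR\Phi)-\Theta(\Phi)=\Theta(\cR\cF\Phi)-\Theta(\cF\Phi).
\]
The right side is zero, by \eqref{E:voronoi} and the induction hypothesis. At one more finite place, multiply $\Phi$ by the characteristic function of a shrinking neighbourhood of $P$. By dominated convergence only the term of $P$ survives in \eqref{E:voronoi}, and the claim follows.

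\emph{Step 3: the Fourier transform changes the signature.} At $v$, fix $(V,Z_0)$ with characteristic polynomial $P$, and write $V=V_w\oplus V_{w'}\oplus V''$. Take $I_0\in V_w$ and $\xi_0\in V_{w'}$, with $x=h(I_0,I_0)$ and $y=h(\xi_0,\xi_0)$ of absolute value $1$. Take $p\in K\otimes F_v$ with components $0$ at $w$ and $w'$. The function
\[
 f(Z)=\tr(p\,\vartheta(Z))-\tr_{L/k}\langle g(Z)^{-1}I_0,\xi_0\rangle
\]
has gradient $p+C$ at $Z_0$. Here $C$ exchanges $V_w$ and $V_{w'}$, kills $V''$, and satisfies $[Z_0,C]=I_0\xi_0^*-\xi_0I_0^*$. Let $i$ and $j$ run over the embeddings belonging to $w$ and $w'$. In an eigenbasis of $Z_0$ over $\C$, the two blocks of $C$ are Cauchy matrices up to diagonal factors, and
\[
 C_{ij}C_{ji}=x_iy_j/(\theta_i-\theta_j)^2 .
\]
Put $N=C^2|V_{w'}$, and write $\theta,\theta'$ for values of the generator at $w,w'$.

If $w'$ is real, then $N=2y\,\Re(x/(\theta-\theta')^2)$. This is positive for a suitable $x$. If $w'$ is complex, put $\alpha=|\theta-\theta'|^{-1}$ and $\beta=|\theta-\bar\theta'|^{-1}$, so that $\alpha\ne\beta$. Then $\det N=(\alpha^2-\beta^2)^2$, and for suitable arguments of $x$ and $y$ we have $\tr N=2(\alpha^2+\beta^2)$. The eigenvalues of $N$ are then $(\alpha\pm\beta)^2$. In both cases $C$ has distinct real eigenvalues on $V_w\oplus V_{w'}$. So for general $p$, the element $p+C$ is separable and has fewer non--real eigenvalues than $Z_0$.

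Let $\phi_w$ and $\phi_{w'}$ be supported near $I_0$ and $\xi_0$, and let $\phi''$ be any Schwartz function on $V''$. For $T\to\infty$ put
\[
 \phi_T=\phi_w(\cdot/T)\otimes\cR^{-1}\big(\phi_{w'}(\cdot/T)\big)\otimes\phi''.
\]
Let $\Phi_T$ be the function \eqref{E:section} attached to $\phi_T$, multiplied by $\psi(T^2\tr(p\,\vartheta(Z)))$. It is negligible unless $I/T$ is near $I_0$. In the variable $Z$, it is a superposition of waves whose phases are $T^2$ times functions close to $f$. Each derivative of the amplitude costs only $O(T)$. Suppose that the supports of $b$, $\phi_w$ and $\phi_{w'}$ are small. Then integration by parts shows that $\cF\Phi_T$ is $O(T^{-\infty})$, in every Schwartz seminorm, outside the set where $-Z/T^2$ is near $p+C$.

At the other real places we use the same construction, with a fixed $\phi$ and a separable $p$. There the number of non--real eigenvalues does not change.

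After cutting off $\cF\Phi_T$, Step 2 shows that $W_{\Phi_T,P}$ is within $O(T^{-\infty})$ of $\mathcal W$. Up to a power of $T$ and a scalar of fixed modulus, this vector is a translate of
\begin{equation}\label{E:vectors}
 W_{\phi_w}\otimes\bw^{-1}W_{\phi_{w'}}\otimes W''
\end{equation}
by $T^{-2}$ at $w$ and $T^2$ at $w'$. Here $W''$ is the fixed vector at the other archimedean places. Translating back costs only a power of $T$. Hence \eqref{E:vectors} lies in $\mathcal W$. The functions $W_{\phi_w}$ and $W_{\phi_{w'}}$ are arbitrary smooth functions supported near $x$ and $y$.

\emph{Step 4: the functional equations.} Let $\chi$ be a Hecke character of $K$ which equals $\eta$ on the units above $v_0$. Let $W$ have archimedean part \eqref{E:vectors}, with $W''$ compactly supported, and component $W_0$ at $v_0$. Then $\Delta_K$ kills every translate of $W$ by $\A_K^\times$. By Hecke's argument, the global zeta integral of $W$ against $\chi$ is entire and satisfies its functional equation.

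At the finite places, choose $W$ so that the local integrals are the $L$--factors. Above $v_0$ the $L$--factor is $1$, and the integral is a nonzero monomial. At $w'$ the local integral is $\gamma(s,\pi_{K,w'}\otimes\chi_{w'})^{-1}$ times a Mellin transform of a bump function. At the other archimedean places it is just such a Mellin transform. We can make these transforms nonzero at any given $s$. Therefore
\[
 L(s,(\pi_K\otimes\chi)_f)\,\gamma(s,\pi_{K,w'}\otimes\chi_{w'})^{-1}
\]
is entire, and the completed $L$--function satisfies its functional equation. Multiplying the bump functions by $|\cdot|^{\pm i\Im s}$ shows that the displayed product grows at most polynomially in vertical strips.

Since $\pi$ is tempered, the gamma factor has no pole in $\Re s<1$, and the Euler product converges for $\Re s>1$. There is no pole on $\Re s=1$, because no $\chi|\cdot|^{it}$ is exceptional. The dual $L$--function is the complex conjugate, so the same holds for it. Hence $L(s,\pi_K\otimes\chi)$ is nice.

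By Lemma~\ref{T:102}, $\pi_K$ agrees outside $v_0$ with an automorphic constituent. Its cuspidal support is unitary, since $\pi$ is tempered, so this constituent is isobaric. A second choice of $v_0$ and strong multiplicity one finish the proof.
\end{proof}

\section{A Converse Theorem for $GL(5)$}\label{S:4}

In this section we prove Theorem~\ref{TM:C}. Put $G=GL_5$, and use smooth vectors at the real places. Let $W_\xi$ be the Whittaker function of $\xi\in\Pi$. Summing over $\gamma\in N_4(F)\backslash GL_4(F)$, put
\[
 U(\xi)=\sum_\gamma W_\xi\begin{pmatrix}\gamma&\\&1\end{pmatrix},\qquad
 V(\xi)=\sum_\gamma W_\xi\begin{pmatrix}1&\\&\gamma\end{pmatrix}.
\]
The functional $U$ is invariant under the stabilizer in $G(F)$ of $H_0=\langle e_1,\dots,e_4\rangle$, and $V$ under that of $\langle e_1\rangle$. By translation we get functionals $U_H$ and $V_L$, for all hyperplanes $H$ and lines $L$ in $F^5$.

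Let $\mathbb P_m$ denote the Fourier coefficient along the unipotent radical of type $(m+1,1,\dots,1)$, against the standard character. Then $\mathbb P_0(U-V)=0$. The unfolding in \cite{CPS1} and \cite{CPS2} proves the following. The function
\[
 h\mapsto\mathbb P_m(U-V_{\langle e_{m+1}\rangle})(h\xi)
\]
on $SL_m(F)\backslash SL_m(\A_F)$ is rapidly decreasing. It is orthogonal to a cuspidal or Eisenstein representation $\sigma$ of $GL(m)$, provided that $L(s,\Pi\times\sigma)$ and all its twists by characters are nice. So our hypotheses give:
\begin{itemize}
\item[$(*)$] For $m=1$ this function is zero. For $m=2$ it is a cusp form, and each of its constituents lies outside the discrete series at some real place.
\end{itemize}

Fix a pure tensor $\xi_f$ with $W_{\xi_f}(1)=1$. For a functional $\ell$ on $\Pi$ and $g\in G(\A_F)$, define a functional on $\Pi_\infty$ by $\ell^g(\xi)=\ell(g(\xi\otimes\xi_f))$. We measure such functionals in the dual of a fixed, sufficiently high Sobolev norm $\nu$. A quantity is \emph{tame} if it is bounded by a fixed power of $\|g\|$ and of the heights of the rational data involved. By the gauge estimates for Whittaker functions, $\|U_H^g\|$ and $\|V_L^g\|$ are tame.

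Let $v$ be a real place, and let $L\subset H\subset F_v^5$ be a line and a hyperplane. A functional $\ell$ on $\Pi_\infty$ has \emph{type $(H,L)$ at $v$} if there are subspaces $H''\subset H'\subset H$, with $\dim H''=2$ and $H'=H''\oplus L$, such that:
\begin{itemize}
\item $\ell$ transforms under the unipotent radical $Y$ of the flag $H'\subset H$ by a unitary character which is trivial on $\Hom(F_v^5/H',H'')$;
\item $\ell\circ\mathcal C=c\,\ell$ with $c\le0$. Here $\mathcal C$ is the Casimir element of $SL(H'')$, acting trivially on $L$ and on a complement of $H'$.
\end{itemize}
We normalize $\mathcal C$ to have eigenvalue $\frac k2(\frac k2-1)$ in weight $k$. By the first condition, the choice of complement does not matter.

For rational $L\subset H$, let $D_{H,L}$ be the constant term of $U_H-V_L$ along the one--dimensional unipotent group $\Hom(F^5/H,L)$.

\begin{lemma}\label{T:401}
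We have $D_{H,L}^g=\sum_j\ell_j$, where $\sum\|\ell_j\|$ is tame, and each $\ell_j$ has type $(g_v^{-1}H,g_v^{-1}L)$ at some real place $v$.
\end{lemma}

\begin{proof}
Expand $U_H-V_L$ successively along $\Hom(F^5/H,H)$, $\Hom(H/H',H')$, and so on. Here $H'\subset H$ and $H''\subset H'$ are the kernels of the successive frequencies. A zero frequency gives a functional invariant under a unipotent radical. It vanishes, because $\Pi_u$ is supercuspidal.

The functional $D_{H,L}$ is the sum of the terms with $L\subset H'$. If $L\subset H''$, we can continue the expansion. It ends in translates of the coefficients with $m=1$ or $m=0$, which vanish. The terms with $L\not\subset H''$ are rational translates of $\mathbb P_2(U-V_{\langle e_3\rangle})$. Decompose each of them into eigenfunctions of the Casimir elements on $SL_2(F)\backslash SL_2(\A_F)$. By $(*)$, the pieces have the stated type.

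The frequencies lie in lattices with tame denominators. A fixed number of integrations by parts makes their sums converge, at a tame cost. The cusp forms on $SL_2$ have tame level, and satisfy tame bounds of uniform moderate growth. So their Sobolev norms of any fixed order are tame. The Sobolev inequality and the Weyl upper bound depend polynomially on the level, and they bound the spectral sum.
\end{proof}

Identify $\mathfrak{gl}_5(\R)$ with its dual by the trace form. Call $X\in\mathfrak{gl}_5(\R)$ \emph{good for $(H,L)$} if the following holds. For every flag $H''\subset H'\subset H$ of dimensions $2,3,4$ with
\begin{equation}\label{E:flag}
 L\subset H',\qquad XH'\subset H,\qquad XH''\subset H',
\end{equation}
we have $L\not\subset H''$, and the map $H''\xrightarrow{X}H'\to H'/L\cong H''$ has non--real eigenvalues. The flag variety is compact, so this is an open condition on $(X,H,L)$.

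For distinct hyperplanes $H$ and $H^*$, put $J=H\cap H^*$, and let $A=\Hom(\R^5/J,J)$, an abelian unipotent group. Its characters correspond to maps $x:J\to\R^5/J$. Every such map has a nonzero kernel, since $\dim J=3$. This is what allows us to dispense with twists on $GL(3)$.

\begin{lemma}\label{T:402}
There are a regular nilpotent $X_0$ and hyperplanes $H_1\ne H_2$ with the following property. The map $J\to\R^5/J$ induced by $X_0$ has a one--dimensional kernel $L$, and $X_0$ is good for $(H_1,L)$ and for $(H_2,L)$.
\end{lemma}

\begin{proof}
Let $X_0$ be multiplication by $t$ on $\R[t]/t^5$. Put $q_1=t^2+1$, $q_2=t^2+2$, and $H_i=q_i^{-1}\langle1,t,t^2,t^3\rangle$. The kernel consists of those $f$ for which $q_1f$ and $q_2f$ both have degree at most $2$. Then $q_2\cdot(q_1f)=q_1\cdot(q_2f)$ holds in $\R[t]$, so $f$ is constant. The only flag satisfying \eqref{E:flag} is $q_i^{-1}\langle1,t\rangle\subset q_i^{-1}\langle1,t,t^2\rangle$. The resulting endomorphism has characteristic polynomial $q_i$.
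\end{proof}

We may take $H_1=H_0$. Choose small relatively compact neighbourhoods $\Omega,\cU_1,\cU_2$ of $X_0,H_1,H_2$, and a small $\epsilon>0$. By continuity they have the following property. Let $H\in\overline{\cU}_1$ and $H^*\in\overline{\cU}_2$, and let $x$ be within $\epsilon$ of a map induced by an element of $\overline\Omega$. Then $L=\ker x$ is a line, and all of $\overline\Omega$ is good for $(H,L)$ and for $(H^*,L)$. Such pairs form a compact set $\mathcal K$.

Take $a\in C_c^\infty(\Omega)$ with $a\ge0$ and $a(X_0)>0$. Take a cutoff function $b$ of small support which equals $1$ near $0$. For $T\to\infty$, let $f_T$ be the product, over the real places, of the functions
\[
 \exp Z\longmapsto b(Z)\,T^{25}\int a(X)e^{-iT\tr(XZ)}\,dX .
\]
The representation $\Pi_\infty$ is tempered and generic, so its rescaled coadjoint orbit tends to the regular nilpotent orbit. Kirillov's character formula therefore gives $|\tr\Pi_\infty(f_T)|\gg1$ (see \cite[\S\S11--12]{NV}). Compact types larger than a high power of $T$ contribute negligibly to this trace. Hence there are vectors $\xi_T'$, each of whose Sobolev norms is $T^{O(1)}$, such that
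\[
 \xi_T=\Pi_\infty(f_T)\xi'_T\quad\text{satisfies}\quad\|\xi_T\|\ge T^{-O(1)}.
\]

\begin{lemma}\label{T:403}
Let $\mathcal D$ lie in the enveloping algebra. Then $\ell(\mathcal D\xi_T)=O(T^{-\infty})\|\ell\|$, uniformly in $\ell$, in each of the following cases.
\begin{enumerate}
\item At some real place, $\ell$ has a type belonging to $\mathcal K$.
\item At some real place, $\ell\circ Z=i\tr(xZ)\ell$ for all $Z\in\mathrm{Lie}(A)$, where $A$ is attached to $(H,H^*)\in\cU_1\times\cU_2$, and $x/T$ is at distance at least $\epsilon$ from the maps induced by $\overline\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $1$, the function $g\mapsto\ell(g\xi'_T)$ is bounded by $T^{O(1)}\|\ell\|$. We integrate it against $\mathcal Df_T$, which is concentrated at $1$ with frequencies in $T\Omega$. Suppose that for each $X\in\overline\Omega$ this function is killed by a semiclassical differential operator, in a bounded family, whose symbol at $X$ is bounded away from zero. Then a partition of unity and integration by parts give the result. In case (2), the operators $(Z-i\tr(xZ))/(T+|x|)$ have this property.

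In case (1), let $x$ be the frequency of $\ell$ on $Y$. By compactness, it is enough to treat a sequence along which $L$ and the flags converge, and $x/T$ converges or tends to infinity. One of the first order operators works, unless $x/T$ tends to the restriction of $X$ to $\mathrm{Lie}(Y)$. In that case the limit flag satisfies \eqref{E:flag}. As $X$ is good, $L$ stays transversal to $H''$. The symbol of $T^{-2}\mathcal C$ at $X$ is $-\frac14$ times the discriminant of the induced endomorphism of $H''$, so it is positive. Since $c\le0$, the operator $(\mathcal C-c)/(T^2+|c|)$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM:C}]
Call a quantity \emph{negligible} if, for every $N$, it is $O_N(T^{-N})$ times a tame quantity. The exponent in the tame bound is not allowed to depend on $N$ or on $\mathcal D$.

\emph{Step 1: approximate invariance.} Let $H,H^*$ be rational hyperplanes with $g_v^{-1}H\in\cU_1$ and $g_v^{-1}H^*\in\cU_2$ for all real $v$. Expand $U_H-U_{H^*}$ along $A$, and write $(\cdot)_x$ for the coefficient of frequency $x$. For each $x$ choose a rational line $L\subset\ker x$ of tame height. The groups $\Hom(F^5/H,L)$ and $\Hom(F^5/H^*,L)$ lie in $A$, and the character $x$ is trivial on them. The two terms coming from $V_L$ cancel, and we get
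\[
 (U_H-U_{H^*})_x=(D_{H,L})_x-(D_{H^*,L})_x .
\]
Translate this by $g$. Either Lemma~\ref{T:403}(2) applies at some real place, or both translated pairs lie in $\mathcal K$ at every real place. In the second case, Lemmas~\ref{T:401} and~\ref{T:403}(1) apply to the right side, because $A$ stabilizes $H$, $H^*$ and $L$. A fixed number of integrations by parts makes the sum over $x$ converge. So $(U_H-U_{H^*})^g(\mathcal D\xi_T)$ is negligible.

For any $g$ there is such an $H^*$ of tame height. It follows that $(U_H-U_{\tilde H})^g(\mathcal D\xi_T)$ is negligible whenever $g_v^{-1}H$ and $g_v^{-1}\tilde H$ lie in $\cU_1$ for all real $v$.

\emph{Step 2: gluing.} We work modulo the centre. Let $\mathcal B$ be the set of $g\in G(\A_F)$ with $g_v^{-1}H_0\in\cU_1$ for all real $v$. It is right invariant under $G(\A_{F,f})$. Every $g$ is moved into $\mathcal B$ by a rational element of tame height, and this remains true if $\cU_1$ is made smaller. Choose a fundamental domain for $G(F)$ in this way, and smooth its characteristic function on the right. We obtain a function $\kappa$ supported in $\mathcal B$, with $\sum_\gamma\kappa(\gamma g)=1$, such that $\gamma$ is tame in terms of $g$ whenever $\kappa(\gamma g)\ne0$. Put
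\[
 \varphi_T(g)=\sum_\gamma\kappa(\gamma g)\,U^{\gamma g}(\xi_T).
\]
This function is left $G(F)$--invariant, and has a fixed level. By Step 1,
\begin{equation}\label{E:approx}
 \varphi_T(g)-U^g(\xi_T)\ \text{ is negligible on }\mathcal B,\text{ with all its right derivatives.}
\end{equation}
Convolve $\varphi_T$ with a matrix coefficient of $\Pi_u^\vee$ which fixes $\xi_f$. This preserves \eqref{E:approx} and makes $\varphi_T$ cuspidal. Recall that a cuspidal function of uniform moderate growth is rapidly decreasing, with bounds controlled by finitely many derivatives. So each $L^2$--Sobolev norm of $\varphi_T$ is $T^{O(1)}$.

Let $z$ be an element of the centre of the enveloping algebra which kills $\Pi_\infty$, or an element of the Hecke algebra of $G(\A_{F,f})$ which kills $\xi_f$. For the same reason, \eqref{E:approx} gives
\begin{equation}\label{E:quasi}
 \|z\varphi_T\|_2=O(T^{-\infty}).
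\end{equation}

\emph{Step 3: a lower bound.} The norm of $\xi_T$ is the $L^2$--norm of $W_{\xi_T}$ on $N_4\backslash GL_4(F_\infty)$. By the standard bounds for tempered Whittaker functions, the region $\|h\|>T^{C}$ contributes less than half of this norm when $C$ is large. So $|W_{\xi_T}(h)|\ge T^{-O(1)}$ for some $h$ of size $T^{O(1)}$. This value is a Fourier coefficient of $n\mapsto U^{nh}(\xi_T)$, and $nh\in\mathcal B$. By \eqref{E:approx}, $|\varphi_T|\ge T^{-O(1)}$ at a point of size $T^{O(1)}$. Its derivatives there are $T^{O(1)}$. Hence $\|\varphi_T\|_2\ge T^{-O(1)}$.

\emph{Step 4: the cuspidal spectrum.} Only finitely many cuspidal representations of our level and central character have infinitesimal character within distance $1$ of that of $\Pi_\infty$. By \eqref{E:quasi}, $\varphi_T$ is within $O(T^{-\infty})$ of their span. Suppose that none of them has finite part $\Pi_f$. Then some Hecke operator $z$ of our level acts as $1$ on all of them and as $0$ on $\Pi_f$. Now \eqref{E:quasi} contradicts Step 3. So there is a cuspidal $\Pi'$ with $\Pi'_f\cong\Pi_f$.

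Finally, compare the functional equations of $\Pi\otimes\chi$ and $\Pi'\otimes\chi$. Choose $\chi$ with real components $|\cdot|^{it_v}$, where the $t_v$ are far apart. The poles of the gamma factors at different places then lie in disjoint horizontal strips. So $L(s,\Pi'_v)$ and $L(s,\Pi_v)$ have the same poles, for each real $v$. These poles have real parts in $\frac12\Z$, so $\Pi'_v$ is tempered. A tempered representation of $GL_5(\R)$ is determined by its $L$--factor. Thus $\Pi'\cong\Pi$.
\end{proof}

\section{Cuspidality of $\sym^5(\rho)$ over a Totally Real Field}\label{S:5}

In this section $E/F$ is a quintic extension. We first assume that every place of $F$ above $2$ splits completely in $E$.

\begin{lemma}\label{T:501}
Under this assumption, $\pi_E$ is cuspidal automorphic for every discrete $\pi$.
\end{lemma}

\begin{proof}
Every field used below has a real place, where the base change of $\pi$ is a discrete series. So each automorphic base change is cuspidal. If $\pi$ has no primitive component, apply Propositions~\ref{T:201} and~\ref{T:301}.

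Suppose next that all primitive components are tetrahedral. Apply Lemma~\ref{T:103} to cyclic cubic extensions $F_j/F$ over which these components become dihedral. We get a cuspidal $\Sigma$ which agrees with $\pi_E$, except for a possible cubic twist at each tetrahedral place. The central characters agree, so these twists are trivial.

In general, apply Lemma~\ref{T:103} to totally real quadratic extensions over which the octahedral components become tetrahedral. We get a $\Sigma$ which agrees with $\pi_E$, except for a possible twist by the sign character of $S_4$ at each octahedral place. We remove these twists by Tunnell's argument. Choose a totally real cubic extension $F'/F$ whose completion at each octahedral place is the field fixed by a Sylow $2$--subgroup of $S_4$. By the previous case, $\pi_{EF'}$ is cuspidal automorphic. So it is the cubic base change of $\Sigma$ (\cite{JPSS}). The Sylow subgroup contains a $4$--cycle, on which the sign is $-1$ and the trace of the parameter is nonzero. Hence the twists do not occur.
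\end{proof}

\begin{lemma}\label{T:502}
Keep the same assumption. Let $u$ be a finite place of $F$ which is inert in $E$.
\begin{enumerate}
\item If $\sigma$ is cuspidal on $GL_m(\A_F)$ with $m\le3$, then $\sigma_E$ agrees outside $u$ with an automorphic constituent.
\item If a Hecke character $\chi$ of $E$ is unramified at $u$, then $\Ind_E^F\chi$ corresponds outside $u$ to an automorphic constituent.
\end{enumerate}
\end{lemma}

There are infinitely many such $u$, since a transitive subgroup of $S_5$ contains a $5$--cycle.

\begin{proof}
Let $I(\chi)$ be the admissible representation of $GL_5(\A_F)$ attached to $\Ind_E^F\chi$. It is tempered, and its central character is automorphic. We have
\[
 L(s,I(\chi)\times\sigma)=L(s,\sigma_E\otimes\chi),
\]
and the same identity holds for the global $\varepsilon$--factors.

Suppose that the restriction of $\chi_u$ to the units is not Galois invariant. Then $I(\chi)_u$ is supercuspidal. The $L$--function above is nice if $\sigma$ is a character, by Hecke, and if $\sigma$ is discrete, by Lemma~\ref{T:501}. By Theorem~\ref{TM:C}, $I(\chi)$ is cuspidal automorphic. Rankin--Selberg theory now shows that $L(s,\sigma_E\otimes\chi)$ is nice for all these $\chi$ and all cuspidal $\sigma$ of rank at most $3$. Lemma~\ref{T:102} over $E$ gives (1).

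For (2), take a Hecke character $\eta$ of $F$ which is ramified at $u$. Let $\sigma$ be cuspidal of rank at most $3$ and unramified at $u$, and let $\Sigma$ be given by (1). Applying (1) with another inert place shows that $\Sigma_u$ and $\sigma_{E,u}$ have the same cuspidal support. So $\Sigma\otimes\chi\eta_E$ and $\sigma_E\otimes\chi\eta_E$ have the same $L$-- and $\varepsilon$--factors at every place. Any character in the cuspidal support of $\Sigma\otimes\chi\eta_E$ is ramified at $u$. Hence this $L$--function is nice, and Lemma~\ref{T:102} over $F$ applies to $I(\chi)$.
\end{proof}

We now drop the assumption at $2$. Fix a finite Galois extension $N/F$ containing $E$. By a \emph{tower} we mean a totally real extension $F'/F$, linearly disjoint from $N$, which is built from cyclic extensions of prime degree.

\begin{lemma}\label{T:503}
Let $K$ be $F$ or $E$, let $\Pi$ be an irreducible admissible representation of $GL_n(\A_K)$, and let $S$ be a finite set of places of $F$ containing those above $2$. Suppose that $\Pi_{KF'}$ agrees outside $S$ with a cuspidal representation, for every tower $F'$ such that $EF'/F'$ splits completely above $2$. Then $\Pi$ itself agrees outside $S$ with a cuspidal representation.
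\end{lemma}

\begin{proof}
Consider the isomorphism classes of the decomposition groups above $2$ in the Galois closure of $E/F$. These groups are solvable. If they are not all trivial, pick a class of maximal order, and a cyclic quotient of it of prime order. Take totally real cyclic extensions $F_j/F$, disjoint from $N$, which realize this quotient at the places of that class and split at the other places above $2$. Over $F_j$, the chosen class is replaced by classes of smaller order. This process terminates. So the lemma follows by induction from Lemma~\ref{T:103}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM:B}]
Choose $N$ to contain the field cut out by the component group of the Zariski closure of the image of $r$. Then $r$ stays irreducible over every tower. Let $S$ consist of the places above $2\infty$ and the places where $r$ ramifies.

Suppose that $E/F$ splits completely above $2$. Lemma~\ref{T:502}(2) gives an isobaric representation which corresponds to $\Ind_E^F\chi$ outside $S$ and $u$. By varying $u$, it does so outside $S$. Its summands are unitary, because the Satake parameters are. If $\chi=1$, the pole of $\zeta_E$ shows that the trivial character is a summand, and we remove it. In both cases, Lemma~\ref{T:104} shows that the representation corresponding to $r$ is cuspidal.

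The general case follows from Lemma~\ref{T:503}, and the equality of $L$--functions from Lemma~\ref{T:104}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TM:A}]
Let $E$ be as in Lemma~\ref{T:101}. By Theorem~\ref{TM:B}, $\rho^\vee\otimes\rho'$ corresponds to a cuspidal representation of $GL_4(\A_F)$. This has trivial central character, and its partial symmetric square $L$--function has a pole at $s=1$. By the descent of Ginzburg, Rallis and Soudry (\cite{GRS}), it is a weak lift from the split group $SO(4)$. Extending to $GSO(4)$, we find cuspidal representations $\pi_1,\pi_2$ of $GL_2(\A_F)$ such that $\pi_{1,v}^\vee\otimes\pi_{2,v}$ corresponds to $\rho_v^\vee\otimes\rho'_v$ for almost all $v$.

A semisimple element of $SO_4(\C)$ is determined by its eigenvalues up to conjugacy in $O_4(\C)$. So, identifying unramified representations with their parameters, we have
\begin{equation}\label{E:adjoint}
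 \{\Ad\pi_{1,v},\Ad\pi_{2,v}\}=\{\Ad\rho_v,\Ad\rho'_v\}.
\end{equation}
Thus $\pi_{1,v}=\epsilon_v\rho_v^*$, for a scalar $\epsilon_v$ and some $\rho^*_v\in\{\rho_v,\rho'_v\}$. We must show that the $\epsilon_v$ can be taken to be the values of a Hecke character. Their squares are the values of $\mu=\omega_{\pi_1}\omega^{-1}$.

For every tower $F'$, the adjoint of $\pi_{1,EF'}$ corresponds almost everywhere to the irreducible representation $\Ad\rho|_{EF'}$. So an automorphic representation which agrees with $\pi_{1,EF'}$ almost everywhere is cuspidal. By Lemma~\ref{T:502}(1), with two choices of $u$, and Lemma~\ref{T:503}, $\pi_{1,E}$ agrees almost everywhere with a cuspidal representation $\Sigma$. The tetrahedral representation $\rho|_E$ is modular (\cite{La}). Two cusp forms on $GL(2)$ with the same adjoint are twists of each other (\cite[Theorem 4.1.2]{Ra}). Hence $\Sigma$ corresponds to $\rho|_E\otimes\chi$, for a Hecke character $\chi$ of $E$ with $\chi^2=\mu\circ N_{E/F}$. Put
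\[
 \chi_0=\chi|_{\A_F^\times}\cdot\mu^{-2},\qquad\text{so that}\quad\chi_0^2=\mu .
\]

If $\rho_v$ has projective order $2$, then it is conjugate to its negative, and $\chi_{0,v}=\pm\epsilon_v$ is all we need. Otherwise every power of $\rho_v^*$ has nonzero trace. Then $\chi_w=\epsilon_v^{[E_w:F_v]}$ for all $w\mid v$, and so $\chi_{0,v}=\epsilon_v^5\epsilon_v^{-4}=\epsilon_v$. In both cases $\pi=\pi_1\otimes\chi_0^{-1}$ satisfies $\pi_v=\rho_v^*$. We obtain $\pi'$ from $\pi_2$ in the same way. Together with \eqref{E:adjoint}, this proves (1).

Now put $\Pi=(\pi\boxtimes\Ad\pi')\otimes\omega^2$, which is automorphic by Kim and Shahidi (\cite{KSh}). The formula in Lemma~\ref{T:101}(3) is symmetric in $\rho$ and $\rho'$. So $\Pi$ corresponds to $\sym^5\rho$ at almost every place, whichever way the pair is matched. By Lemma~\ref{T:104}, $\Pi$ is cuspidal and $L(s,\sym^5\rho)=L(s,\Pi_f)$.

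The other representations in Lemma~\ref{T:101}(4) are also symmetric in $\rho$ and $\rho'$. They correspond to $1$, $\pi\boxplus\pi'$, $\Ad\pi\boxplus\Ad\pi'$, $\pi\boxtimes\pi'$, $\sym^3\pi$ and $\sym^4\pi$ (\cite{GJ}, \cite{Ra}, \cite{KSh}, \cite{K1}). With Lemma~\ref{T:104}, this gives (2).

Finally, suppose that $\rho$ corresponds to a cuspidal $\pi_0$. Then $L(s,(\pi\boxplus\pi')\times\pi_0^\vee)$ has a pole at $s=1$. So $\pi_0$ is one of $\pi$ and $\pi'$, and by (1) the other corresponds to $\rho'$. This proves (3).
\end{proof}

\end{document}
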